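# From Vlasov–Poisson to nonlinear gyrokinetics in general magnetic geometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the nonlinear electrostatic gyrokinetic equations of Frieman and Chen from the three-dimensional Vlasov–Poisson system with a strong external magnetic field. The field may be curved and sheared, and the plasma may have several species and gradients of density and temperature. The result holds for all times and for weak solutions. The initial data need only be bounded and have free energy of the size prescribed by the gyrokinetic ordering. We prove that this bound propagates, and that the fluctuations in a typical flux tube converge, along subsequences, to weak solutions of the gyrokinetic equations. Fast plasma waves may carry a fixed fraction of the free energy, but they add no term to the limit.

## 1. Introduction and results

### 1.1 Previous work

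Frénod and Sonnendrücker [FS1] asked whether the interaction of strongly magnetized particles can be expressed through their averaged motion, or whether the gyration generates additional effects. They answered this for a constant magnetic field, in a regime where only the motion along the field survives.

The averaged model used for plasma turbulence is the nonlinear gyrokinetic system [FC, DKOL, Ab]. It describes fluctuations of relative size $\varepsilon$ around a local Maxwellian, where $\varepsilon$ is the Larmor radius. They vary on the scale $\varepsilon$ across the field and on the scale $1$ along it. The known derivations of this system are formal. The closest rigorous results are the following.

* **Guiding-centre limits.** Here the electric field does not vary over a Larmor radius. See Golse and Saint-Raymond [GS1] and, for the two-dimensional drift limit, also [Br, SR, Mi].
* **Finite Larmor radius limits in a constant magnetic field.** The self-consistent problem is treated in two dimensions in [FS2, Bo, BFH]. Han-Kwan [HK] treats three dimensions with a screened Poisson equation. In these scalings the collective response of the plasma is not part of the singular operator, and the limit has no polarization density.
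* **General three-dimensional fields.** Filbet and Rodrigues [FR] obtain the drifts, with error bounds, for a given or smoothed electric field.

The authors of [FR] describe the state of the art as a choice "between linear models that neglect couplings due to self-consistent fields or nonlinear ones set in a deceptively simple geometry". Golse [Go] lists the derivation of gyrokinetic models in varying magnetic fields as an open problem.

To my knowledge, Theorem 1 below is the first derivation of the nonlinear Frieman–Chen system from a Vlasov equation, even for a constant field. It includes gyroaverages, polarization, the mirror force, magnetic drifts and shear, the gradient drive, and the $E\times B$ nonlinearity.

### 1.2 The Vlasov–Poisson system

Let $B$ be a smooth divergence-free field on a flat torus $\mathbb T^3$, and put $b=B/|B|$. There are finitely many species. We omit the species index, and $\sum$ without an index is a sum over species. Each species has a charge $Z\ne0$, a mass $m>0$, and smooth positive profiles $n(x),T(x)$. Put
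$$a=Z/m,\qquad M=n\,(m/2\pi T)^{3/2}e^{-m|v|^2/2T}.$$
Fix $\lambda>0$ and a smooth function $\tau(x)$ that is either identically zero or positive. For $0<\varepsilon\le1$ consider
$$\partial_tf+Df+aE\cdot\nabla_vf=0,\qquad D=v\cdot\nabla_x+\frac a\varepsilon(v\times B)\cdot\nabla_v,\tag{1.1}$$
$$E=-\varepsilon\nabla\Phi,\qquad \tau\Phi-\lambda^2\varepsilon^2\Delta\Phi=\frac1\varepsilon\sum Z\int(f-M)\,dv.\tag{1.2}$$
If $\tau=0$ and $\sum Zn=0$, this is the Vlasov–Poisson system with Coulomb interaction and Debye length $\lambda\varepsilon$. Taking $\tau>0$ adds a species with a linearized Boltzmann response.

We assume:

**(H1)** $B\cdot\nabla n=B\cdot\nabla T=0$, and $\nabla n,\nabla T$ vanish near $\{B=0\}$.

**(H2)** If $\tau=0$, there is a smooth divergence-free field $\mathbf j$, vanishing near $\{B=0\}$, with $\mathbf j\times B=\nabla P$, where $P=\sum nT$.

Constant profiles satisfy these conditions for every $B$. Tokamak and stellarator fields with a smooth flux function $\psi$ are also covered. Multiply the field by a cutoff function of $\psi$, and take profiles that depend on $\psi$ and vary only where the cutoff equals one. If $\operatorname{curl}B\times B=\nabla P_0(\psi)$ with $P_0'\neq0$ there, then (H2) holds with $\mathbf j=(P'/P_0')\operatorname{curl}B$.

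A *weak solution* is a global distributional solution with $0\le f\le\|f(0)\|_\infty$ whose energy
$$\sum\iint\tfrac m2|v|^2f+\tfrac{\varepsilon^2}2\int(\tau\Phi^2+\lambda^2|E|^2)$$
does not exceed its initial value. Such solutions exist by the usual regularization [Ar, HH], since the magnetic force does no work. They satisfy $\int f\,dv\in L^\infty_tL^{5/3}_x$ and $E\in L^\infty_tW^{1,5/3}_x$. They are therefore renormalized solutions [DL].

With $H(f|M)=f\log(f/M)-f+M$, define the free energy density
$$F^\varepsilon(t,x)=\frac1{\varepsilon^2}\sum T\int H(f|M)\,dv+\frac12\big(\tau\Phi^2+\lambda^2|E|^2\big).$$
Our only assumption on the data is
$$0\le f^\varepsilon(0)\le C_0,\qquad \int_{\mathbb T^3}F^\varepsilon(0,x)\,dx\le C_0.\tag{1.3}$$
For example, if $\tau>0$, it holds for $f^\varepsilon(0)=M(1+\varepsilon k^\varepsilon)\geq 0$ with any uniformly bounded $k^\varepsilon$, however oscillatory.

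### 1.3 Flux tubes and the gyrokinetic system

Let $e^{zB}$ be the flow of $B$. Fix a plane $\Pi\subset\mathbb R^3$, identified with $\mathbb R^2$. Call $x_0$ *transversal* if $B(x_0)\notin\Pi$. By Fubini's theorem we may choose $\Pi$ so that almost every point of $\{B\ne0\}$ is transversal. The flux tube at $x_0$ is
$$X^\varepsilon(y,z)=e^{zB}(x_0+\varepsilon y),\qquad y\in\mathbb R^2,\ z\in\mathbb R.$$

Put $g^\varepsilon=(f^\varepsilon-M)/\varepsilon$, and extend $g^\varepsilon$ and $E^\varepsilon$ by zero to $t<0$. Let $\Xi^\varepsilon(x_0)$ be the triple $(g^\varepsilon(0),g^\varepsilon,E^\varepsilon)$ evaluated at $x=X^\varepsilon(y,z)$. We fix Borel representatives, and use the precise Sobolev representatives of $\Phi$ and $E$. The choice is immaterial for almost every $x_0$.

For transversal $x_0$, the map $(\alpha,z)\mapsto e^{zB}(x_0+\alpha)$ gives local coordinates near $\alpha=0$. They satisfy $B\cdot\nabla\alpha_i=0$ and $B\cdot\nabla z=1$. Define
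$$\nabla_\perp=\nabla\alpha_1\,\partial_{y_1}+\nabla\alpha_2\,\partial_{y_2},\qquad \rho=\frac{v\times B}{a|B|^2},\qquad Y_i=y_i+\rho\cdot\nabla\alpha_i,$$
$$u=v\cdot b,\qquad v_\perp=v-ub,\qquad e=|v|^2/2,$$
$$v_E=\frac{E\times B}{|B|^2},\qquad v_d=\frac{b}{a|B|}\times\Big(u^2\,b\cdot\nabla b+\tfrac12|v_\perp|^2\nabla\log|B|\Big).$$

**In limit equations, all background quantities, including $\nabla M=\nabla_xM$, are evaluated on the field line $e^{zB}x_0$.** If $\theta$ is the angle of $v_\perp$, then $dy\,dv=dY\,du\,de\,d\theta$. The gyroaverage $\langle\cdot\rangle$ is the average over $\theta$ at fixed $(Y,u,e)$. On functions of $(z,Y,u,e)$ put
$$\mathcal T=\frac u{|B|}\partial_z+\tfrac12|v_\perp|^2(\operatorname{div}b)\,\partial_u+v_d\cdot\nabla_\perp .$$

The gyrokinetic system for $h(t,z,Y,u,e)$ and $\phi(t,z,y)$, with $E=-\nabla_\perp\phi$ and initial datum $g^0$, is
$$\partial_t\Big(h-\frac{ZM}T\langle\phi\rangle\Big)+\mathcal Th+\langle v_E\rangle\cdot(\nabla_\perp h+\nabla M)=-1_{t>0}\,v_d\cdot\nabla M-\frac{ZMu}{T|B|}\Lambda+\delta(t)\langle g^0\rangle,\tag{1.4}$$
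$$\Big(\tau+\sum\frac{Z^2n}T-\lambda^2\nabla_\perp^2\Big)\phi=\sum Z\int h\,dv.\tag{1.5}$$
The integral in (1.5) is taken at fixed $y$.

The first two terms on the right of (1.4) are independent of $Y$. They do not appear in the equations for nonzero perpendicular wave numbers, which are those of [FC]. The first is the neoclassical source. In the second, $\Lambda=0$ if $\tau>0$. If $\tau=0$, then $\Lambda(t,z)$ is a distribution, the parallel gradient of the $y$-independent part of the potential.

A *weak solution* vanishes for $t<0$, has $\phi,\nabla_y\phi\in L^2_{\rm loc}$ and $h/\sqrt M\in L^2_{\rm loc}(dt\,dz\,dy;L^2_v)$, and satisfies (1.5) in distributions. It satisfies (1.4) against all $C_c^\infty$ functions of $(t,z,Y,u,e)$. This makes sense because $\mathcal T$ and $\langle v_E\rangle\cdot\nabla_\perp$ are divergence free.

We call $(g^0,g,E)$ a *gyrokinetic solution at $x_0$* if, for such a weak solution and for $t>0$,
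$$g=\rho\cdot\nabla M-\frac{ZM}T\phi+h,\qquad E=-\nabla_\perp\phi .$$

### 1.4 Results

Throughout, (H1) and (H2) hold, and $f^\varepsilon$ are weak solutions satisfying (1.3).

**Theorem 1 (gyrokinetic limit).** *Let $\varepsilon\to0$ along any sequence.*

*(a) For almost every transversal $x_0$, a subsequence of $\Xi^\varepsilon(x_0)$ converges in distributions, globally in time, to a gyrokinetic solution at $x_0$.*

*(b) Let $x_0$ be uniformly distributed on $\mathbb T^3$. The laws of $(x_0,\Xi^\varepsilon(x_0))$ are tight on $\mathbb T^3\times H^{-4}_{\rm loc}$. Every limit law is invariant under translations in $y$. It is the law of a pair $(x_0,\Xi)$ such that, almost surely on the event that $x_0$ is transversal, $\Xi$ is a gyrokinetic solution at $x_0$.*

This follows from two results.

**Theorem 2 (the ordering propagates).** *There is $C$, independent of $\varepsilon$, such that $\int F^\varepsilon(t,x)\,dx\le Ce^{Ct}$ for almost every $t>0$.*

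**Theorem 3 (limit in one flux tube).** *Put*
$$\mathcal E_R^\varepsilon(x_0)=\int_{-R}^R\int_{\mathbb R^2}\Big(F^\varepsilon(0,X^\varepsilon)+\int_0^RF^\varepsilon(t,X^\varepsilon)\,dt\Big)\frac{dy\,dz}{(1+|y|)^3}.$$
*Suppose that $x_0^\varepsilon\to x_0$, that $x_0$ is transversal, and that $\sup_\varepsilon\mathcal E^\varepsilon_R(x_0^\varepsilon)<\infty$ for each $R$. Then a subsequence of $\Xi^\varepsilon(x_0^\varepsilon)$ converges in distributions to a gyrokinetic solution at $x_0$.*

These are compactness theorems, like the Navier–Stokes limit of the Boltzmann equation. We do not prove uniqueness of the limit or a rate. The ratio $\lambda$ of Debye length to Larmor radius is arbitrary but fixed.

### 1.5 Method

The main difficulty is the product of the electric field and the fluctuation. Neither factor need be compact, because undamped Bernstein waves oscillate at frequency $1/\varepsilon$. These waves can also carry energy between flux tubes, so the energy in one tube is controlled only after integration in time. The product is then merely bounded in $L^1$ in the two variables $(t,z)$, which is critical.

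An algebraic cancellation removes the contribution of fast frequencies. For the remaining frequencies we show that an $L^1$ source in two dimensions has an isotropic defect measure away from countably many points. The stability of the Maxwellian forces such a defect to contribute nothing. The exceptional points are removable.

The entropy scaling and the use of $\sqrt f$ come from hydrodynamic limits [BGL, GS2]. Cancellations for fast waves appear for fluids in [LM, GaS]. The reduction to atoms follows [Li], and bounded kernels like the one in Lemma 6(c) appear in [BB].

## 2. Proof of Theorem 2

Write $\mathcal F(t)=\int F^\varepsilon dx$ and $\log M=c(x)-m|v|^2/2T$. Set
$$\mathcal C(x,f)=T(f\log f-f-cf),\qquad K=\nabla_x\mathcal C .$$
Here and in (2.2), derivatives of functions of $(x,v,f)$ are taken at fixed $f$. We have
$$TH(f|M)=\mathcal C+\tfrac m2|v|^2f+TM.$$
Thus, up to a constant, $\varepsilon^2\mathcal F$ is the energy plus $\sum\iint\mathcal C$.

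By (H1), $K\cdot B=0$, and $K$ vanishes near $\{B=0\}$. Differentiating the identities $\partial_f\mathcal C(x,M)=-\frac m2|v|^2$ and $\mathcal C(x,M)=-\frac m2|v|^2M-TM$ gives
$$K(x,M)=-\nabla(TM),\qquad \partial_fK(x,M)=-T\,\nabla M/M.\tag{2.1}$$

**A truncated corrector.** Let $W=C_1(1+|v|)^{-8}$, with $C_1$ so large that $\log(W/M)\ge1+c_1(1+|v|^2)$ for some $c_1>0$. Let $\chi$ be a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. If $\tau>0$, define $\mathbf j=B\times\nabla P/|B|^2$. Put
$$V(x,f)=\frac{B\times K}{|B|^2}-\frac{(\mathbf j\cdot b)\,b}{\sum n}f,\qquad G(x,v,f)=\frac1a\,\chi(f/W)\,v\cdot V(x,f).$$
Since $W$ is radial, $a(v\times B)\cdot\nabla_vG=-\chi\,v\cdot K$. The renormalized equation therefore gives
$$\frac d{dt}\iint(\mathcal C+\varepsilon G)=\iint\Big[(1-\chi)\,v\cdot K+\varepsilon v\cdot\nabla_xG+\varepsilon aE\cdot\nabla_vG\Big].\tag{2.2}$$
To justify (2.2), smooth $f\log f$ at zero and insert a radial cutoff in $v$. Both can be removed, because $f$ is bounded with finite energy, $\int f\,dv\in L^{5/3}$ and $E\in L^{5/2}$.

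**The tail.** Where $W\le f\le C_0$,
$$|v\cdot K|\le C(1+|v|^2)f\le CH(f|M).$$
So the first term on the right of (2.2) is at most $C\varepsilon^2\mathcal F$.

**Comparison with $M$.** As functions of $\sqrt f$, the quantities $G$, $v\cdot\nabla_xG$ and $\nabla_vG$ are Lipschitz with constant
$$C(1+|v|)^2\sqrt W(1+|\log W|)\in L^2_v.$$
Also $(\sqrt f-\sqrt M)^2\le H(f|M)$. Hence their velocity integrals differ from the values at $f=M$ by at most $C\varepsilon\sqrt{F^\varepsilon}$.

**The values at $M$.** First, $\int G\,dv=0$ by parity. Second, (2.1) and (H1) give $\partial_fV(x,M)\cdot\nabla M=0$, so
$$\iint v\cdot\nabla_xG=\frac1{3a}\iint|v|^2\operatorname{div}_x\big[V(x,M(x,v))\big]=0.$$
Third, (2.1) gives $\sum\int a\nabla_vG\,dv=\sum\int V(x,M)\,dv=-\mathbf j$. The resulting term is
$$-\varepsilon\int E\cdot\mathbf j=-\varepsilon^2\int\Phi\operatorname{div}\mathbf j .$$
It vanishes if $\tau=0$, and is at most $C\varepsilon^2\sqrt{\mathcal F}$ if $\tau>0$.

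Integrate (2.2), sum over species and add the energy inequality. Since $|E|\le C\sqrt{F^\varepsilon}$, we get
$$\mathcal F(t)\le\mathcal F(0)+C\sqrt{\mathcal F(0)}+C\sqrt{\mathcal F(t)}+C\int_0^t(1+\mathcal F).$$
Gronwall's lemma completes the proof. ∎

## 3. The equations in a flux tube

From here to the end of Section 6.1 we assume the hypotheses of Theorem 3, and write $p=(t,z)$.

On bounded sets of $y$, the map $X^\varepsilon$ is a local diffeomorphism for small $\varepsilon$. Its Jacobian, divided by its value at $y=0$, is a function $J^\varepsilon(y)\to1$. All background coefficients converge in $C^\infty_{\rm loc}$ to their values on the field line.

We use the pointwise bounds
$$\int(\sqrt f-\sqrt M)^2dv\le C\varepsilon^2F^\varepsilon,\qquad\int(1+|v|^2)f\,dv\le C(1+\varepsilon^2F^\varepsilon).\tag{3.1}$$
The second follows from Young's inequality $fs\le H(f|M)+M(e^s-1)$, with $s$ a small multiple of $1+|v|^2$.

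### 3.1 An exact bilinear equation

Put $N=\sqrt M$ and $Q=ZN/T$. Define $w$ by
$$\sqrt f=N+\varepsilon\rho\cdot\nabla N+\tfrac\varepsilon2w .$$
The function $\sqrt f$ solves (1.1). We have $a(v\times B)\cdot\nabla_v\rho=-v_\perp$, $\ b\cdot\nabla N=0$ and $2a\nabla_vN=-Qv$. It follows that
$$\partial_tw+Dw+aE\cdot\nabla_vw=\varepsilon^{-1}Q\,v\cdot E+S+\delta(t)w(0),\tag{3.2}$$
where
$$S=(v\cdot E)\,\rho\cdot\nabla Q-2v_E\cdot\nabla N-2v\cdot\nabla_x(\rho\cdot\nabla N).$$
Here $w,\Phi,E,S$ are extended by zero to $t<0$. For $t\geq0$,
$$g^\varepsilon=Nw+\rho\cdot\nabla M+\varepsilon^{-1}(\sqrt f-N)^2.\tag{3.3}$$
Since $\rho\cdot\nabla M$ is odd in $v$, equation (1.2) becomes
$$\tau\Phi+\lambda^2\varepsilon\operatorname{div}E=\sum Z\int Nw\,dv+O(\varepsilon F^\varepsilon).\tag{3.4}$$

If $\tau>0$, put $\Phi^\flat=0$. If $\tau=0$, put $\Phi^\flat(p)=\int\Phi\varpi\,dy$, for a fixed $\varpi\in C_c^\infty(\mathbb R^2)$ of integral one. Let $\phi=\Phi-\Phi^\flat$ and $E^\flat=-\varepsilon\partial_z\Phi^\flat$. Then $\tau\Phi=\tau\phi$, and
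$$E=-\nabla_\perp\phi-\varepsilon\partial_z\phi\,\nabla z+E^\flat\nabla z.\tag{3.5}$$

When $\tau=0$ we have $E^\flat=\int B\cdot E\,\varpi\,dy$ and $|\nabla_y\phi|\le C|E|$, locally uniformly in $z$. The Poincaré and Hardy inequalities then give
$$\int|\phi|^2(1+|y|)^{-5}dy\le C\int|E|^2(1+|y|)^{-3}dy.$$

Write $L^2_k=L^2((1+|y|)^{-k}dy)$. Let $\mathsf H$ be the complex Hilbert space of tuples $(w,\phi,E,E^\flat)$ with one $w\in L^2_v(L^2_3)$ for each species, $\phi\in L^2_5$, $E\in (L^2_3)^3$ and $E^\flat\in\mathbb C$. The sequence $U^\varepsilon=(w^\varepsilon,\phi^\varepsilon,E^\varepsilon,E^{\flat,\varepsilon})$ is bounded in $L^2_{\rm loc}(\mathbb R^2_p;\mathsf H)$. We pass to a subsequence with
$$U^\varepsilon\rightharpoonup U,\qquad w^\varepsilon(0)\rightharpoonup w^0.$$

### 3.2 Test functions invariant under gyration

**Lemma 4.** *If $B\cdot\nabla\psi=0$, the average over $\theta$ of $v\cdot\nabla_x(\rho\cdot\nabla\psi)$ at fixed $x$ is $v_d\cdot\nabla\psi$.*

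*Proof.* We have $a\rho\cdot\nabla\psi=v\cdot A$ with $A=b\times\nabla\psi/|B|$. The average of $v\otimes v$ is $(u^2-\frac12|v_\perp|^2)\,b\otimes b+\frac12|v_\perp|^2I$. Let $\kappa=b\cdot\nabla b$. From $A\cdot b=0$ and $(\operatorname{curl}b)_\perp=b\times\kappa$ we get
$$b\otimes b:\nabla A=-\kappa\cdot A=\frac{b\times\kappa}{|B|}\cdot\nabla\psi,\qquad \operatorname{div}A=\frac{b\times(\kappa+\nabla\log|B|)}{|B|}\cdot\nabla\psi.$$
Substitution gives the result. ∎

Fix a species and $\zeta\in C_c^\infty(\mathbb R^4)$. Let $\zeta^\varepsilon=\zeta(Y,u,e)$, with the coefficients in $Y$ and $u$ evaluated at $X^\varepsilon(y,z)$. The singular terms cancel in
$$DY_i=v\cdot\nabla_x(\rho\cdot\nabla\alpha_i),\qquad Du=v\otimes v:\nabla b,\qquad De=0 .$$
Thus $D\zeta^\varepsilon$ converges locally uniformly. By Lemma 4, the gyroaverage of its limit is $\mathcal T\zeta$.

Put $q=w+Q\phi$. In (3.2), substitute
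$$\varepsilon^{-1}Q\,v\cdot E=-D(Q\phi)+\phi\,v\cdot\nabla Q-Q(v\cdot\nabla z)\partial_z\Phi^\flat .$$
Integration against $\zeta^\varepsilon$ gives
$$\operatorname{div}_p\mathbf A^\varepsilon_\zeta+\beta_\zeta^\varepsilon\,\partial_z\Phi^{\flat,\varepsilon}=\mathcal N^\varepsilon_\zeta+I^\varepsilon_\zeta+\delta(t)\int w^\varepsilon(0)\zeta^\varepsilon.\tag{3.6}$$
All integrals here are with respect to $J^\varepsilon dy\,dv$, and
$$\mathbf A_\zeta^\varepsilon=\int\big(w^\varepsilon,\ (v\cdot\nabla z)q^\varepsilon\big)\zeta^\varepsilon,\qquad\beta^\varepsilon_\zeta=\int Q\,(v\cdot\nabla z)\,\zeta^\varepsilon,$$
$$\mathcal N^\varepsilon_\zeta=\int w^\varepsilon\,aE^\varepsilon\cdot\nabla_v\zeta^\varepsilon,\qquad I_\zeta^\varepsilon=\int\Big[q^\varepsilon D\zeta^\varepsilon+(S^\varepsilon+\phi^\varepsilon v\cdot\nabla Q)\zeta^\varepsilon\Big].$$

The right side of (3.6) is locally bounded as a measure in $p$. Also, $\beta^\varepsilon_\zeta\to\beta_\zeta=\int Qu\zeta/|B|$ in $C^\infty_{\rm loc}$. For one species we fix $\zeta_*=u\chi_*$, with $\chi_*\ge0$ chosen so that $\beta_{\zeta_*}$ never vanishes.

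### 3.3 Regularity of the field at the Larmor scale

**Lemma 5.** *Let $(\omega,k,\eta)$ be dual to $(t,z,y)$. For $\chi\in C_c^\infty(\mathbb R^2_p\times\mathbb R^2_y)$,*
$$\int(|\eta|+\varepsilon|k|)\,|\widehat{\chi E^\varepsilon}|^2\le C_\chi .$$

*Proof.* Work in the variables $(t/\varepsilon,y,z/\varepsilon)$. There the continuity equation and the div–curl system for $E$ have uniformly smooth, nondegenerate coefficients. Let
$$\Omega_j=\{|y|<R,\ |z/\varepsilon-j|<1\},\qquad j\in\mathbb Z,\quad |j|\le R/\varepsilon,$$
and let $\Omega_j\Subset\Omega_j'\Subset\Omega_j''$ be fixed enlargements. Put $d=\int f\,dv$.

Consider the mass localized by a cutoff that equals one on $\Omega_j'$ and is supported in $\Omega_j''$. By (3.1), this mass and its derivative in $t/\varepsilon$ are bounded by $C\int_{\Omega_j''}(1+\varepsilon^2F^\varepsilon)$. Apply $W^{1,1}\subset L^\infty$ on unit intervals of $t/\varepsilon$. Since $\varepsilon^2d(t/\varepsilon)\,d(z/\varepsilon)=dt\,dz$, we obtain, for some $R'$,
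$$\operatorname*{ess\,sup}_{0<t<R}\int_{\Omega_j'}d\le C(1+\mathcal E^\varepsilon_{R'})\le C.$$

By (3.1) and $f\le C_0$,
$$|d-n|\le C\varepsilon\sqrt{F^\varepsilon}(1+\sqrt d),\qquad d^{5/3}\le C(1+\varepsilon^2F^\varepsilon).$$
Split according to whether $d$ exceeds a large constant. This gives $d-n=d_1+d_2$ with $|d_1|\le C\varepsilon\sqrt{F^\varepsilon}$, $\ 0\le d_2\le d$ and $d_2^{5/3}\le C\varepsilon^2F^\varepsilon$. On $\Omega_j'$, interpolation gives
$$\|d_2\|_{3/2}^2\le\|d_2\|_1^{1/3}\|d_2\|_{5/3}^{5/3}\le C\varepsilon^2\int_{\Omega_j'}F^\varepsilon .$$

Now use (1.2), the interior div–curl estimate, and the three-dimensional embedding $W^{1,3/2}\subset H^{1/2}$. They yield
$$\|E(t)\|^2_{H^{1/2}(\Omega_j)}\le C\int_{\Omega_j'}F^\varepsilon(t).$$
Sum over $j$, multiply by $\varepsilon$ and integrate in $t$. ∎

## 4. Defect measures with $L^1$ sources

Let $\mathcal K=[0,\infty]\times S^1$ be the compactification of $\mathbb R^2\setminus\{0\}$ in polar coordinates $(|\xi|,\xi')$. For finite $|\xi|$ we write $\xi=|\xi|\xi'=(\omega,k)$. Fourier transforms are unitary.

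We use the existence theorem for one-scale H-measures [Ta, AEL]. Suppose that finitely many sequences $V_i^\varepsilon$ tend weakly to zero in $L^2_{\rm loc}(\mathbb R^2)$. Then, along a subsequence, there is a nonnegative Hermitian matrix $(\mu_{ij})$ of Radon measures on $\mathbb R^2\times\mathcal K$ such that
$$\lim\int\sigma(\varepsilon\xi)\,\widehat{\chi_1V_i^\varepsilon}\;\overline{\widehat{\chi_2V^\varepsilon_j}}\,d\xi=\int\chi_1\overline{\chi_2}\,\sigma\,d\mu_{ij}$$
for all $\chi_1,\chi_2\in C_c(\mathbb R^2)$ and $\sigma\in C(\mathcal K)$.

As in [Gé], apply this, with a diagonal extraction, to the coordinates of $U^\varepsilon-U$ in an orthonormal basis of $\mathsf H$. The measure $\mu=\sum_i\mu_{ii}$ is locally finite. The matrix $d\mu_{ij}/d\mu$ is nonnegative with trace one. The columns of its square root are measurable $\mathsf H$-valued functions $U_l$, $l\in\mathbb N$, with $\sum_l\|U_l\|^2=1$. We call them the *amplitudes*.

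A *moment* is a sequence $A^\varepsilon(p)=\mathfrak a^\varepsilon(p)U^\varepsilon(p)$, where the linear functionals $\mathfrak a^\varepsilon(p)$ converge in norm, locally uniformly, to a continuous $\mathfrak a(p)$. Write $A=\mathfrak aU$ and $A_l=\mathfrak aU_l$. Approximation by finitely many coordinates gives, for two moments and real $\chi$,
$$\lim\int\sigma(\varepsilon\xi)\,\widehat{\chi(A^\varepsilon-A)}\;\overline{\widehat{\chi(\tilde A^\varepsilon-\tilde A)}}\,d\xi=\int\chi^2\sigma\sum_lA_l\overline{\tilde A_l}\,d\mu.\tag{4.1}$$

A statement holds *off atoms* if it holds $\mu$-almost everywhere outside $\mathcal A\times\mathcal K$, for some countable $\mathcal A\subset\mathbb R^2$.

**Lemma 6.** *Let $A_0^\varepsilon$ be a moment, and let $\mathbf A^\varepsilon=(A_1^\varepsilon,A_2^\varepsilon)$ and $\tilde{\mathbf A}^\varepsilon$ be pairs of moments. Let $r^\varepsilon,\tilde r^\varepsilon$ be locally bounded sequences of measures on $\mathbb R^2$.*

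*(a) If $\varepsilon\operatorname{div}_p\mathbf A^\varepsilon+A_0^\varepsilon=\varepsilon r^\varepsilon$, then $i\xi\cdot\mathbf A_l+A_{0,l}=0$ off atoms on $\{|\xi|<\infty\}$.*

*(b) Under the same hypothesis, let $\tilde A^\varepsilon=\int E^\varepsilon\cdot\psi(y)\,dy$ with $\psi\in C_c^\infty$. Then $\sum_lA_{1,l}\overline{\tilde A_l}=0$ almost everywhere on $\{|\xi|=\infty\}$.*

*(c) Suppose $\operatorname{div}_p\mathbf A^\varepsilon=r^\varepsilon$ and $\operatorname{div}_p\tilde{\mathbf A}^\varepsilon=\tilde r^\varepsilon$. For some countable $\mathcal A$, the restriction of*
$$\sum_l(\xi'\cdot\mathbf A_l)\overline{(\xi'\cdot\tilde{\mathbf A}_l)}\;\mu$$
*to $\{p\notin\mathcal A,\ |\xi|=0\}$ is invariant under rotations of $\xi'$.*

*Proof.* We first record a criterion. Suppose Radon measures $\pi$ and $\nu\ge0$ satisfy
$$\Big|\int\chi^2d\pi\Big|\le C\Big(\int|\chi|\,d\nu\Big)^2\quad\text{for all real }\chi\in C_c^\infty.\tag{4.2}$$
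Then $\pi$ is carried by the atoms of $\nu$. Indeed, approximation gives $|\pi(O)|\le C\nu(O)^2$ for bounded Borel sets $O$. If $O$ contains no atom, partition it into sets of arbitrarily small $\nu$-measure to get $\pi(O)=0$.

Let $\vartheta\in C_c^\infty(\mathbb R^2)$ be radial and equal to one near zero.

(a) The equation shows that $A_0=0$. Moreover,
$$\varepsilon\operatorname{div}\big(\chi(\mathbf A^\varepsilon-\mathbf A)\big)+\chi A_0^\varepsilon=\varepsilon\chi r^\varepsilon+\varepsilon\nabla\chi\cdot\mathbf A^\varepsilon-\varepsilon\operatorname{div}(\chi\mathbf A).$$
Take Fourier transforms and multiply by $\vartheta(\varepsilon\xi/R)$. The last two terms tend to zero in $L^2$. Because the dimension is two, the first term on the right has $L^2$ norm at most $C_R\int|\chi|\,d|r^\varepsilon|$.

Let $\nu$ be a weak limit point of $|r^\varepsilon|$. By (4.1), the projection to $\mathbb R^2_p$ of $\vartheta(\xi/R)^2\sum_l|i\xi\cdot\mathbf A_l+A_{0,l}|^2\mu$ satisfies (4.2). Let $R\to\infty$.

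(b) If $\varepsilon|\xi|\ge2R^2$ with $R\geq1$, then either $\varepsilon|k|>R$, or $\varepsilon|k|\le R$ and $\varepsilon|\omega|\ge R^2$. On the first set, $\widehat{\chi\tilde A^\varepsilon}$ has $L^2$ norm $O(R^{-1/2})$ by Lemma 5. On the second, the equation gives
$$|\widehat{\chi A_1^\varepsilon}|\le R^{-1}|\widehat{\chi A_2^\varepsilon}|+R^{-2}|\widehat{\chi A_0^\varepsilon}|+C/|\omega|,$$
and the $L^2$ norm of the right side there is also $O(R^{-1/2})$. The fixed weak limits contribute $o(1)$. Thus (4.1) is $O(R^{-1/2})\|\sigma\|_\infty$ for $\sigma$ supported in $\{|\xi|\ge2R^2\}$. Let $R\to\infty$.

(c) Put $r=\operatorname{div}\mathbf A$ and $\tilde r=\operatorname{div}\tilde{\mathbf A}$. Let $\nu$ be a weak limit point of $|r^\varepsilon-r|+|\tilde r^\varepsilon-\tilde r|$. By Rellich's theorem,
$$\operatorname{div}\big(\chi(\mathbf A^\varepsilon-\mathbf A)\big)=\chi(r^\varepsilon-r)+o(1)\quad\text{in }H^{-1},\tag{4.3}$$
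and likewise for $\tilde{\mathbf A}^\varepsilon$.

Let $\Omega\in C^\infty(S^1)$ have mean zero. For $\varepsilon<\delta$ consider the multiplier
$$\Omega(\xi')\,|\xi|^{-2}\big(\vartheta(\varepsilon\xi/\delta)-\vartheta(\xi)\big).$$
Its kernel is $\int_1^{\delta/\varepsilon}\mathsf k(sp)\,ds/s$, where $\mathsf k$ is the kernel of $-\Omega(\xi')|\xi|^{-2}\,\xi\cdot\nabla\vartheta$. The function $\mathsf k$ is Schwartz, and $\mathsf k(0)=0$ because $\Omega$ has mean zero. Hence $|\mathsf k(p)|\le C\min(|p|,|p|^{-1})$. The kernel is therefore bounded uniformly in $\varepsilon$ and $\delta$.

Apply the associated sesquilinear form to $\chi(r^\varepsilon-r)$ and $\chi(\tilde r^\varepsilon-\tilde r)$. In the limit its modulus is at most $C_\Omega(\int|\chi|d\nu)^2$. By (4.3) and (4.1), the limit equals
$$\int\chi^2\,\Omega(\xi')\,\vartheta(\xi/\delta)\sum_l(\xi'\cdot\mathbf A_l)\overline{(\xi'\cdot\tilde{\mathbf A}_l)}\,d\mu .$$
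The fixed cutoff $\vartheta(\xi)$ contributes nothing, since compactly supported weakly null sequences have Fourier transforms tending to zero locally uniformly.

Let $\delta\to0$ and apply (4.2). Taking for $\Omega$ each nonconstant character of $S^1$ proves (c). ∎

Define the gyration operator on the field line by
$$L=v\cdot\nabla_\perp+a(v\times B)\cdot\nabla_v.$$
In the variables $(Y,u,e,\theta)$, with $\theta$ suitably oriented, $L=a|B|\partial_\theta$.

Multiply (3.2) by $\varepsilon$. Test this equation, (3.5) and (3.4) against countable dense families of compactly supported smooth functions of $(y,v)$ or of $y$. Each resulting equation has the form in Lemma 6(a). So, off atoms on $\{|\xi|<\infty\}$, every amplitude satisfies
$$i(\omega+k\,v\cdot\nabla z)w+Lw=Q\,v\cdot E,\tag{4.4}$$
$$E=-\nabla_\perp\phi-ik\phi\nabla z+E^\flat\nabla z,\tag{4.5}$$
$$\tau\phi+\lambda^2(\nabla_\perp+ik\nabla z)\cdot E=\sum Z\int Nw\,dv.\tag{4.6}$$
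For almost every $p$, the weak limit $U(p)$ satisfies the same equations with $\xi=0$.

## 5. Consequences of the linear constraints

In this section $z$ is fixed, and $U=(w,\phi,E,E^\flat)$ denotes an arbitrary element of $\mathsf H$. Put
$$\mathcal B_\zeta(U)=\operatorname{Re}\int\overline w\;aE\cdot\nabla_v\big[\zeta(Y,u,e)\big]\,dy\,dv .$$

### 5.1 Fast waves exert no mean force

**Lemma 7.** *Suppose that $U$ satisfies (4.4) and (4.5).*

*(a) If $\xi\ne0$, then $\mathcal B_\zeta(U)=0$.*

*(b) If $\xi=0$, then $E^\flat=0$, the function $q=w+Q\phi$ is independent of $\theta$, and*
$$\mathcal B_\zeta(U)=\operatorname{Re}\int\overline{\langle w\rangle}\,\langle v_E\rangle\cdot\nabla_\perp\zeta=\operatorname{Re}\int\overline q\,\langle v_E\rangle\cdot\nabla_\perp\zeta .$$
*In particular, $\mathcal B_\zeta(U)=0$ if $\langle w\rangle$ is independent of $Y$.*

*Proof.* Write $\nabla z=b/|B|+\nabla_\perp\gamma$, with $\gamma(y)$ real and linear. If $k\ne0$, replace $\phi$ by $\phi-E^\flat/(ik)$, and then multiply $w,\phi,E$ by $e^{ik\gamma}$. If $k=0$, replace $\phi$ by $\phi-E^\flat\gamma$. Neither operation changes $\mathcal B_\zeta$. With $k_\parallel=k/|B|$, the equations become
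$$i(\omega+k_\parallel u)w+Lw=Q\,v\cdot E,\qquad E=-\nabla_\perp\phi-ik_\parallel\phi\,b+E_0b.$$
The constant $E_0$ is $0$ if $k\ne0$, and $E^\flat/|B|$ if $k=0$. Note that $\phi\in H^1_{\rm loc}$.

Expand in Fourier series in $\theta$ at fixed $(Y,u,e)$, and put $\ell_j=ja|B|+k_\parallel u$. Since $v\cdot E=-(L+ik_\parallel u)\phi+uE_0$,
$$i(\omega+\ell_j)w^{(j)}=-i\ell_jQ\phi^{(j)}+\delta_{j0}\,QuE_0.\tag{5.1}$$
By the chain rule,
$$aE\cdot\nabla_v\zeta=v_E\cdot\nabla_\perp\zeta+a(E\cdot b)\,\partial_u\zeta+a(v\cdot E)\,\partial_e\zeta.$$
The $j$th coefficient of this function is $\mathcal X_j\phi^{(j)}+\delta_{j0}\,aE_0(\partial_u+u\partial_e)\zeta$, where
$$\mathcal X_j\phi=\frac{B\times\nabla_\perp\phi}{|B|^2}\cdot\nabla_\perp\zeta-ia(k_\parallel\partial_u\zeta+\ell_j\partial_e\zeta)\,\phi .$$
For fixed $(u,e)$, the operator $\mathcal X_j$ is a real, compactly supported, divergence-free vector field in $Y$, plus multiplication by an imaginary function. Therefore
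$$\operatorname{Re}\int\overline{\phi^{(j)}}\,\mathcal X_j\phi^{(j)}\,dY=0.\tag{5.2}$$

If $(j,k)\ne(0,0)$, then $\ell_j\ne0$ for almost every $u$. By (5.1), either $\phi^{(j)}=0$, or $w^{(j)}$ is a real multiple of $\phi^{(j)}$ with a factor independent of $Y$. By (5.2), this harmonic contributes nothing to $\mathcal B_\zeta$.

There remains $j=k=0$, where $i\omega w^{(0)}=QuE_0$. If $\omega\ne0$, then $w^{(0)}$ is independent of $Y$ and $\overline{w^{(0)}}E_0$ is imaginary. Since $\int\mathcal X_0\phi^{(0)}dY=0$, the contribution again vanishes. This proves (a).

If also $\omega=0$, then $E_0=0$, so $\phi$ was not modified. Equation (5.1) gives $q^{(j)}=0$ for $j\ne0$. The formulas in (b) follow from $\mathcal X_0\phi^{(0)}=\langle v_E\rangle\cdot\nabla_\perp\zeta$ and (5.2). ∎

### 5.2 Rigidity of slow states

Call $U\in\mathsf H$ *slow* if it satisfies (4.4)–(4.6) with $\xi=0$. Slow states form a closed subspace. By Lemma 7 they satisfy
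$$\Big(\tau+\sum\frac{Z^2n}T-\lambda^2\nabla_\perp^2\Big)\phi=\sum Z\int Nq\,dv.\tag{5.3}$$
For $c\in\mathbb R$ define, for each species,
$$\mathcal R_c[U]=uq-c\langle w\rangle=(u-c)q+cQ\langle\phi\rangle .$$

**Lemma 8.**

*(a) If $U$ is slow and $\mathcal R_c[U]$ is affine in $y$ for some $c$, then $w$ is independent of $y$.*

*(b) Suppose that slow states $U_c$ are given for almost every $c$, and that $\nabla_y\mathcal R_c[U_c]$ does not depend on $c$. Then $\mathcal R_c[U_c]$ is affine in $y$.*

*Proof.* Let $\mathcal S_0$ consist of the functions $\psi(y)$ with $\hat\psi\in C_c^\infty(\mathbb R^2\setminus\{0\})$, and let $(\cdot,\psi)$ denote the pairing in $y$. A tempered distribution annihilates $\mathcal S_0$ exactly when it is a polynomial. Polynomials in $L^2_5$ are affine, and those in $L^2_3$ are constant.

*The dispersion function.* Let $M_\parallel(u)$ be the centred Gaussian density of variance $T/m$. Put $\eta_\perp=\eta_1\nabla\alpha_1+\eta_2\nabla\alpha_2$. Taking Fourier transforms in $y$ gives
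$$\int M\langle\phi\rangle\,dv_\perp=nM_\parallel(u)\,\Gamma\phi,\qquad\Gamma(\eta)=\frac1n\int M\,\mathrm J_0(|\eta_\perp||\rho|)^2\,dv\in(0,1],$$
where $\mathrm J_0$ is the Bessel function. For nonreal $\sigma$ define the multiplier
$$\mathcal D(\sigma,\eta)=\tau+\lambda^2|\eta_\perp|^2+\sum\frac{Z^2n}T\Big(1-\Gamma+\Gamma\int\frac{uM_\parallel}{u-\sigma}\,du\Big).$$
It is smooth and even in $\eta$. In $\sigma$ it extends continuously to each closed half-plane, including infinity.

For $\eta\ne0$ it has no zero there, which is Penrose stability [Pe]. Indeed,
$$\operatorname{Im}(\sigma\mathcal D)=\operatorname{Im}\sigma\,\Big[\tau+\lambda^2|\eta_\perp|^2+\sum\frac{Z^2n}T\Big(1-\Gamma+\Gamma\int\frac{u^2M_\parallel}{|u-\sigma|^2}\,du\Big)\Big].$$
This is nonzero off the real axis. Its limit at $c\pm i0$ is $\pm\pi c^2\sum Z^2n\Gamma M_\parallel(c)/T$, which is nonzero for $c\ne0$. Finally, $\mathcal D>0$ at $0$ and at $\infty$.

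Thus, for $\psi\in\mathcal S_0$, the map $\sigma\mapsto\mathcal D(\sigma)^{-1}\psi\in\mathcal S_0$ is bounded and holomorphic in the Schwartz topology on each half-plane. It is continuous up to the boundary.

*Boundary values.* For slow $U$ and real $c$, set
$$\mathcal G(\sigma)=\sum Z\int\frac{N\,\mathcal R_c[U]}{u-\sigma}\,dv=\sum Z\int\frac{u-c}{u-\sigma}Nq\,dv+c\sum\frac{Z^2n}T\Big(\int\frac{M_\parallel\,du}{u-\sigma}\Big)\Gamma\phi .$$
Both $q$ and $Q\langle\phi\rangle$ belong to $L^2_v(L^2_5)$, and $N$ is Gaussian. Hence $\mathcal G$ is the Cauchy integral of a function in $L^2(\mathbb R_u;L^2_5)$. Therefore
$$\Psi(\sigma)=\big(\mathcal G(\sigma),\mathcal D(\sigma)^{-1}\psi\big)$$
belongs to the Hardy space $H^2$ of both half-planes. Dominated convergence and (5.3) give $\mathcal G(c\pm i0)=\mathcal D(c\pm i0)\phi$. Consequently
$$\Psi(c+i0)=\Psi(c-i0)=(\phi,\psi).\tag{5.4}$$

(a) Here $\Psi=0$ for every $\psi$, so $\phi$ is affine by (5.4). Then $\langle\phi\rangle$, $q$ and $w$ are affine in $y$. Since $w\in L^2_v(L^2_3)$, it is constant in $y$.

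(b) Now $\Psi$ does not depend on $c$. By (5.4), its upper and lower boundary values agree almost everywhere. The two Hardy spaces intersect trivially in $L^2(\mathbb R)$, so $\Psi=0$. Hence every $\phi_c$ is affine, and
$$(\mathcal R_c[U_c],\psi)=(u-c)(q_c,\psi).$$
The locally integrable function $\Theta(u)=\int|(\mathcal R_c[U_c],\psi)|^2dv_\perp$ does not depend on $c$. It satisfies $\int\Theta(u)(u-c)^{-2}du<\infty$ for almost every $c$. Taking $c$ to be a Lebesgue point shows that $\Theta=0$ almost everywhere. This holds for every $\psi\in\mathcal S_0$, which proves (b). ∎

## 6. Passage to the limit

### 6.1 Proof of Theorem 3

From now on $U$ is again the weak limit of $U^\varepsilon$.

**Step 1: the defect.** We claim that, in distributions,
$$\mathcal N_\zeta^\varepsilon\to\mathcal B_\zeta(U)+\mathfrak d_\zeta,\tag{6.1}$$
where $\mathfrak d_\zeta$ is the projection of $\sum_l\mathcal B_\zeta(U_l)\,\mu$ to $\mathbb R^2_p$.

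Replace $E^\varepsilon$ by its mollification in $y$ at scale $\delta$. By Lemma 5, this changes $\mathcal N_\zeta^\varepsilon$ by $O(\delta^{1/2})$ in $L^1_{\rm loc}$, uniformly in $\varepsilon$. The coefficients may be replaced by their limits, with an error $o(1)$.

The mollified quadratic form is compact on $\mathsf H$ and depends continuously on $z$. It is therefore a locally uniform limit of finite sums of products of moments. So (4.1), with $\sigma=1$, proves (6.1) for the mollified form. Letting $\delta\to0$ proves the claim.

We next show that $\sum_l\mathcal B_\zeta(U_l)=0$ off atoms.

**Step 2: the region $|\xi|>0$.** For finite $|\xi|$ this is Lemma 7(a). At $|\xi|=\infty$, apply Lemma 6(b) to the tested equation (3.2). It shows that the trace-class tensor $\sum_lw_l\otimes\overline{E_l}$ vanishes. Hence $\sum_l\mathcal B_\zeta(U_l)=0$ there too.

**Step 3: the region $|\xi|=0$.** Off atoms, all amplitudes here are slow. Write $\xi'=(\omega',k')$. Then
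$$\xi'\cdot\mathbf A_{\zeta,l}=\int R_l\,\zeta\,dy\,dv,\qquad R_l=\omega'\langle w_l\rangle+\frac{k'u}{|B|}\,q_l .$$
If $k'\ne0$, then $R_l=(k'/|B|)\,\mathcal R_c[U_l]$ with $c=-\omega'|B|/k'$.

Take a countable dense family of test functions for each species. Let $(\zeta_i)$ list all their first and second derivatives in $Y$. Then $\beta_{\zeta_i}=0$. By (3.6), the divergence of
$$\mathbf A^\varepsilon_{\zeta_i}-\frac{\beta^\varepsilon_{\zeta_i}}{\beta^\varepsilon_{\zeta_*}}\,\mathbf A^\varepsilon_{\zeta_*}$$
is locally bounded as a measure. The ratio tends to zero in $C^\infty_{\rm loc}$, so this pair of moments has the same amplitudes as $\mathbf A_{\zeta_i}^\varepsilon$.

Disintegrate the restriction of $\mu$ to $\{|\xi|=0\}$ into measures $\mu_p$ on $S^1$. Apply Lemma 6(c). Outside a countable set, and for almost every $p$ with respect to the projected measure, there are constants $C_{ij}$ such that
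$$\sum_l\Big(\int R_l\zeta_i\Big)\overline{\Big(\int R_l\zeta_j\Big)}\;\mu_p(d\xi')=C_{ij}\,d\xi'.\tag{6.2}$$

Fix such a $p$, and let $\varrho(\xi')$ be the density of the absolutely continuous part of $\mu_p$. Fix $j$ such that $\zeta_j$ is a second derivative. For Lebesgue-almost every $\xi'$ with $k'>0$, define
$$U_c=\frac{k'}{|B|}\,\varrho(\xi')\sum_l\overline{\Big(\int R_l\zeta_j\Big)}\,U_l,\qquad c=-\frac{\omega'|B|}{k'}.$$
The series converges in $\mathsf H$, so $U_c$ is slow. By (6.2),
$$\int\mathcal R_c[U_c]\,\zeta_i=C_{ij}\quad\text{for all }i.$$
The function $\mathcal R_c[U_c]$ is independent of $\theta$, so these identities determine its gradient in $y$. That gradient is therefore independent of $c$. Lemma 8(b) shows that $\mathcal R_c[U_c]$ is affine, and hence $C_{jj}=0$.

Returning to (6.2), we find that every $R_l$ is affine in $y$, for $\mu_p$-almost every $\xi'$. If $k'\ne0$, Lemma 8(a) shows that $w_l$ is independent of $y$. If $k'=0$, then $\langle w_l\rangle=\pm R_l$ is affine, and it is constant in $y$ because $w_l\in L^2_v(L^2_3)$. In both cases Lemma 7(b) gives $\mathcal B_\zeta(U_l)=0$ for every $\zeta$.

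We have proved that each $\mathfrak d_\zeta$ is carried by a countable set.

**Step 4: the linear terms.** The weak limit is slow for almost every $p$. Thus $q$ is independent of $\theta$, and $v\cdot E=-L\phi$. Since $L\rho=-v_\perp$ and $b\cdot\nabla Q=0$,
$$(v\cdot E)\,\rho\cdot\nabla Q+\phi\,v\cdot\nabla Q=-L(\phi\,\rho\cdot\nabla Q).$$
This has zero integral against $\zeta$. The last term of $S$ is averaged by Lemma 4, applied to $N$ at fixed $e$.

Equation (3.6) for $\zeta_*$ shows that $\partial_z\Phi^{\flat,\varepsilon}$ converges to a distribution $\Lambda'$. By (6.1) and Lemma 7(b), the limit of (3.6) is
$$\begin{aligned}\partial_t\int\langle w\rangle\zeta+\partial_z\int\frac{uq}{|B|}\zeta+\beta_\zeta\Lambda'={}&\int q\,\big(\mathcal T\zeta+\langle v_E\rangle\cdot\nabla_\perp\zeta\big)-2\int\zeta\,\big(1_{t>0}\,v_d+\langle v_E\rangle\big)\cdot\nabla N\\&+\delta(t)\int w^0\zeta+\mathfrak d_\zeta .\end{aligned}\tag{6.3}$$

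**Step 5: removal of the atoms.** Apart from $\beta_\zeta\Lambda'$ and $\mathfrak d_\zeta$, every term in (6.3) belongs to $H^{-1}_{\rm loc}+L^1_{\rm loc}$. For the initial term this is the trace theorem.

A measure on $\mathbb R^2$ in this space has no atoms. To see this, test it against logarithmic cutoffs that take values in $[0,1]$, equal one at a given point, have shrinking supports, and tend to zero in $H^1$.

If $\tau>0$, then $\Lambda'=0$, and so $\mathfrak d_\zeta=0$. If $\tau=0$, put $\Lambda=\Lambda'-\mathfrak d_{\zeta_*}/\beta_{\zeta_*}$. By (6.3) for $\zeta_*$, it belongs to $H^{-1}_{\rm loc}+L^1_{\rm loc}$. The purely atomic measure $\mathfrak d_\zeta-(\beta_\zeta/\beta_{\zeta_*})\mathfrak d_{\zeta_*}$ then belongs to the same space, so it vanishes. In both cases (6.3) holds with $\Lambda$ in place of $\Lambda'$ and with no defect.

**Step 6: identification.** Put $h=Nq$. On the field line, $N$ depends only on $e$, so we may replace $\zeta$ by $N\zeta$. We have
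$$N\langle w\rangle=h-\frac{ZM}T\langle\phi\rangle,\qquad2N\nabla N=\nabla M.$$
The last term in (3.3) tends to zero in $L^1_{\rm loc}$ by (3.1), and the same is true at $t=0$. Hence, for $t>0$, $g^\varepsilon$ converges to $\rho\cdot\nabla M-ZM\phi/T+h$. Likewise $g^\varepsilon(0)$ converges to $g^0=Nw^0+\rho\cdot\nabla M$, and $\langle g^0\rangle=N\langle w^0\rangle$.

Products $\chi(t,z)\zeta(Y,u,e)$ span a dense set of test functions. So (6.3) is the weak form of (1.4), and (5.3) is (1.5). ∎

### 6.2 Proof of Theorem 1

For fixed $(y,z)$, the map $x_0\mapsto e^{zB}(x_0+\varepsilon y)$ preserves volume. Theorem 2 therefore gives
$$\int_{\mathbb T^3}\mathcal E^\varepsilon_R(x_0)\,dx_0\le C_R.\tag{6.4}$$

(a) By Fatou's lemma, $\sum_{R\in\mathbb N}2^{-R}\mathcal E_R^\varepsilon(x_0)/C_R$ has a finite lower limit for almost every $x_0$. Apply Theorem 3 along a subsequence on which this sum is bounded.

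(b) By (3.1),
$$\int|g^\varepsilon|\,dv\le C\big(\sqrt{F^\varepsilon}+\varepsilon F^\varepsilon\big),\qquad |E^\varepsilon|\le C\sqrt{F^\varepsilon}.$$
Bounded subsets of $L^1_{\rm loc}$ are relatively compact in $H^{-4}_{\rm loc}$ in dimension at most seven. So (6.4) and Markov's inequality show that the laws of
$$\big(x_0,\ \Xi^\varepsilon(x_0),\ (\mathcal E_R^\varepsilon(x_0))_{R\in\mathbb N}\big)$$
are tight.

Along any subsequence on which these laws converge, Skorokhod's theorem provides copies that converge almost surely. Almost every sample consists of points $x_0^\varepsilon\to x_0$ for which each $\mathcal E^\varepsilon_R(x_0^\varepsilon)$ is bounded and $\Xi^\varepsilon(x_0^\varepsilon)\to\Xi$. If $x_0$ is transversal, Theorem 3 identifies $\Xi$ as a gyrokinetic solution at $x_0$.

Finally, the translate of $\Xi^\varepsilon(x_0)$ by $y_0$ is $\Xi^\varepsilon(x_0+\varepsilon y_0)$. The translated pair thus has the same law as $(x_0-\varepsilon y_0,\Xi^\varepsilon(x_0))$. Letting $\varepsilon\to0$ proves the translation invariance. ∎
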